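# Minimal surfaces bounded by two horizontal circles in ℝ³, ℍ²×ℝ and 𝕊²×ℝ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hauswirth proved that a compact embedded minimal annulus of index at most one in ℍ²×ℝ, ℝ³ or 𝕊²×ℝ, bounded by two horizontal circles, is foliated by circles. We remove the index hypothesis in all three spaces. In ℍ²×ℝ, in ℝ³, and over a hemisphere in 𝕊²×ℝ, we also remove the hypothesis that the surface is an annulus. In ℝ³ this proves Meeks' convex curve conjecture for every pair of circles.

## 1. Introduction

Let $M$ be ℍ², ℝ² or 𝕊², of curvature $\kappa\in\{-1,0,1\}$, and let $t$ be the height on $M\times\mathbb R$. A *circle* is a simple closed curve of constant geodesic curvature in $M$. Surfaces are smooth up to the boundary.

### Known results

Shiffman [Sh] proved that a minimal annulus in ℝ³ bounded by circles in parallel planes is foliated by circles. The Main Theorem of Hauswirth [H] gives the same conclusion for compact embedded annuli in $M\times\mathbb R$ whose Jacobi operator has index at most one.

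For $\kappa\ne0$, the closest later results I know are the following.

- In ℍ²×ℝ, Nelli, Sa Earp, Santos and Toubiana [NSST] proved rotational symmetry when the two boundary circles are vertical translates of each other.
- In 𝕊²×ℝ, Hauswirth, Kilian and Schmidt [HKS] proved that complete properly embedded minimal annuli are foliated by circles. A compact annulus need not a priori extend to such a surface.

In ℝ³, Meeks conjectured in 1978 that a compact connected minimal surface bounded by two convex curves in parallel planes is an annulus. There are partial results by Schoen [Sc] (two planes of symmetry), Meeks and White [MW] (stability hypotheses), Ros [R] (vertical translates) and Traizet [Tr] (close planes, among other cases). The conjecture is recorded as open even for two circles with different axes; see [Tr, §1] and, in November 2026, [Tk, §1.1].

### New results

**Theorem A.** *Let $\Sigma\subset M\times\mathbb R$ be a compact connected embedded minimal surface with boundary $(C_0\times\{0\})\cup(C_1\times\{h\})$, where $C_0,C_1$ are circles and $h>0$. Assume one of the following:*

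1. *$M=\mathbb H^2$ or $M=\mathbb R^2$;*
2. *$M=\mathbb S^2$ and $\Sigma\subset B\times\mathbb R$ for an open hemisphere $B$;*
3. *$M=\mathbb S^2$ and $\Sigma$ is an annulus.*

*Then $\Sigma$ is an annulus and every horizontal section of $\Sigma$ is a circle.*

Nothing is assumed about the index. In cases 1 and 2, nothing is assumed about the genus.

A compact connected minimal surface in ℝ³ bounded by two convex curves in parallel planes is embedded [EWW]. A nonplanar minimal surface foliated by circles in parallel planes is part of a catenoid or a Riemann example (Riemann; see [MP]). Hence Theorem A gives:

**Corollary.** *Every compact connected immersed minimal surface in ℝ³ bounded by two circles in distinct parallel planes, each covered once, is an annular piece of a catenoid or a Riemann example.*

Case 3 follows from an estimate for arbitrary boundary curves. In §4 we define a Möbius-invariant *defect* $\delta\ge0$ of a simple closed curve, which vanishes exactly for circles.

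**Theorem B.** *Let $\Sigma\subset M\times\mathbb R$ be a compact embedded minimal annulus with one boundary curve at height $0$ and the other at height $h>0$. Let $\delta(t)$ be the defect of its section at height $t$. If $\kappa\ge0$, then $\delta$ is convex on $[0,h]$. If $\kappa=-1$, then $h<\pi$ and*
$$\delta(t)\le\frac{\delta(0)\sin(h-t)+\delta(h)\sin t}{\sin h}.$$

We do not settle Meeks' conjecture for general convex curves. We make no claim about positive genus in 𝕊²×ℝ outside case 2.

### Method

We replace Shiffman's Jacobi field by an angle attached to *pairs* of points at the same height. It satisfies two sine-Gordon type equations (§3), which together give a maximum principle. For arbitrary genus, we linearize one of these equations along pairs of mirror points (§6). This gives a monotone quantity along the symmetry curves of $\Sigma$, and its boundary values force rigidity (§7).

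The angle is the Doyle–Schramm conformal angle from the theory of knot energies (see [KS]). The use of a two-point function is inspired by Andrews [A] and Brendle [B]. The reflection argument in §5 is that of Alexandrov and Schoen [Sc].

## 2. Preliminaries

Write $\operatorname{sn}r=\sinh r,\ r,\ \sin r$ for $\kappa=-1,0,1$. Put $\operatorname{cs}=\operatorname{sn}'$, $\operatorname{tn}=\operatorname{sn}/\operatorname{cs}$ and $\operatorname{ct}=\operatorname{cs}/\operatorname{sn}$. Then $\operatorname{cs}'=-\kappa\operatorname{sn}$ and $\operatorname{cs}^2+\kappa\operatorname{sn}^2=1$. We use freely the strong maximum principle, the Hopf boundary lemma, and the interior analyticity of minimal surfaces.

Let $\Sigma$ be as in Theorem A or B. Since $t$ is harmonic on $\Sigma$, we have $0<t<h$ in the interior and $dt\ne0$ along $\partial\Sigma$. The following height bound is known; we include its proof.

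**Lemma 1.** *If $\kappa=-1$, then $h<\pi$.*

*Proof.* In the half-plane model, the surfaces $\{\operatorname{Im}z=c\sin t,\ 0<t<\pi\}$ with $c>0$ are minimal. They are the parabolic catenoids of Hauswirth and Daniel (see [FMMR, §2.2]).

If $h\ge\pi$, then $\sin t/\operatorname{Im}z$ has a positive interior maximum on $\Sigma\cap\{0\le t\le\pi\}$. There $\Sigma$ touches a parabolic catenoid from one side. By the maximum principle, $\Sigma$ contains that whole unbounded surface, contradicting compactness. ∎

Put $\kappa_0=\max(-\kappa,0)$. By Lemma 1 we can fix $\rho>0$ with $\kappa_0<\rho^2<\pi^2/h^2$. The function $\phi(t)=\cos(\rho(t-h/2))$ then satisfies
$$\phi>0\ \text{ on }[0,h],\qquad \phi''=-\rho^2\phi. \tag{1}$$

We recall the structure equations of [H]. Orient $M$, and let $J$ be rotation by $\pi/2$. Near a point where $dt\neq0$, a minimal surface has a conformal parametrization $(F(x,y),y)$, with $F$ a harmonic map into $M$. Conformality gives a unit field $T$ and a real function $\omega$ with
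$$F_x=\cosh\omega\;T,\qquad F_y=\sinh\omega\;JT. \tag{2}$$
The equations $\nabla_xF_x+\nabla_yF_y=0$ and $\nabla_yF_x=\nabla_xF_y$ give
$$\nabla_xT=-\omega_y\,JT,\qquad \nabla_yT=\omega_x\,JT. \tag{3}$$
Let $k$ be the curvature of the horizontal sections with respect to $JT$. From (3) and its integrability condition,
$$k=-\frac{\omega_y}{\cosh\omega},\qquad \omega_{xx}+\omega_{yy}+\kappa\sinh\omega\cosh\omega=0. \tag{4}$$
The vector $(JT-\sinh\omega\,\partial_t)/\cosh\omega$ is a unit normal. It changes sign when $x$ is replaced by $-x$.

## 3. The two-point identity

Consider two minimal patches $(F_j(x_j,y),y)$, $j=1,2$, as in (2), with data $T_j,\omega_j$. Let $r(x_1,x_2,y)$ be the distance from $F_1(x_1,y)$ to $F_2(x_2,y)$. Assume $r>0$, and also $r<\pi$ if $\kappa=1$.

Let $e_j$ be the unit tangent at $F_j$ of the minimizing geodesic from $F_1$ to $F_2$. Define, locally,
$$T_j=\cos\beta_j\,e_j+\sin\beta_j\,Je_j,\qquad \alpha=\beta_1+\beta_2.$$
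For $\varepsilon=\pm1$ put
$$\Delta_\varepsilon=(\partial_{x_1}+\varepsilon\,\partial_{x_2})^2+\partial_y^2 .$$

**Proposition 2.** *We have $\Delta_\varepsilon\alpha=V_\varepsilon\sin\alpha$, where*
$$V_\varepsilon=\frac{\operatorname{cs}^2(r/2)\cos(\beta_1-\beta_2)-\varepsilon\cosh(\omega_1-\varepsilon\omega_2)}{\operatorname{sn}^2(r/2)}.$$
*In particular, $V_{-1}\ge\kappa$ and $V_{+1}\le-\kappa$.*

*Proof.* Define real 1-forms by
$$dF_j=a_je_j+b_jJe_j,\qquad \nabla e_j=\eta_j\,Je_j .$$
First variation of length gives $dr=a_2-a_1$. The normal component of the Jacobi field along the geodesic, at distance $\sigma$ from $F_1$, is
$$\frac{b_1\operatorname{sn}(r-\sigma)+b_2\operatorname{sn}\sigma}{\operatorname{sn}r}.$$
Differentiating at $\sigma=0$ and $\sigma=r$ gives
$$\eta_1=\frac{b_2-b_1\operatorname{cs}r}{\operatorname{sn}r},\qquad \eta_2=\frac{b_2\operatorname{cs}r-b_1}{\operatorname{sn}r}. \tag{5}$$
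By (3), $d\beta_j+\eta_j=\theta_j$, where $\theta_j=-\partial_y\omega_j\,dx_j+\partial_{x_j}\omega_j\,dy$. Hence
$$d\alpha=\theta_1+\theta_2-\operatorname{ct}(r/2)\,(b_2-b_1). \tag{6}$$

Restrict to a plane $x_1=x$, $x_2=\varepsilon x+\text{const}$, with the metric $dx^2+dy^2$. Its Laplacian is $\Delta_\varepsilon$. On this plane both $\theta_j$ are divergence free and both $F_j$ are harmonic. The $Je_j$-component of the harmonic map equation is
$$\operatorname{div}b_j=-a_j\cdot\eta_j .$$
Taking the divergence of (6), we get
$$\Delta_\varepsilon\alpha=\frac{(a_2-a_1)\cdot(b_2-b_1)}{2\operatorname{sn}^2(r/2)}+\operatorname{ct}(r/2)\,(a_2\cdot\eta_2-a_1\cdot\eta_1).$$
Insert (5), and use $\operatorname{sn}r=2\operatorname{sn}(r/2)\operatorname{cs}(r/2)$ and $1+\operatorname{cs}r=2\operatorname{cs}^2(r/2)$. This gives
$$\operatorname{sn}^2(r/2)\,\Delta_\varepsilon\alpha=\operatorname{cs}^2(r/2)\,(a_1\cdot b_1+a_2\cdot b_2)-(a_1\cdot b_2+a_2\cdot b_1). \tag{7}$$

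By (2),
$$a_1+ib_1=e^{i\beta_1}(\cosh\omega_1\,dx+i\sinh\omega_1\,dy),$$
$$a_2+ib_2=e^{i\beta_2}(\varepsilon\cosh\omega_2\,dx+i\sinh\omega_2\,dy).$$
Taking imaginary parts of complex bilinear dot products yields
$$2a_j\cdot b_j=\sin2\beta_j,\qquad a_1\cdot b_2+a_2\cdot b_1=\varepsilon\cosh(\omega_1-\varepsilon\omega_2)\sin\alpha .$$
Since $\sin2\beta_1+\sin2\beta_2=2\sin\alpha\cos(\beta_1-\beta_2)$, equation (7) is the stated identity. The bounds follow from $\cosh\ge1$ and $1-\operatorname{cs}^2=\kappa\operatorname{sn}^2$. ∎

## 4. Annuli: proof of Theorem B and of case 3

### The defect

View $M$ in its standard conformal model in the Riemann sphere. Orientation-preserving isometries are then Möbius maps, and the circles of $M$ are the round circles contained in $M$.

For a smooth regular simple closed curve $\Gamma:\mathbb R/\ell\mathbb Z\to M$, put
$$Q(x_1,x_2)=\frac{\Gamma'(x_1)\Gamma'(x_2)}{(\Gamma(x_1)-\Gamma(x_2))^2},\qquad 0<x_2-x_1<\ell .$$
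This is nonzero and Möbius invariant, so it is defined even if $\Gamma$ passes through $\infty$. The function $Q/|Q|$ extends continuously, with value $1$, to both edges of the strip. Let $\alpha$ be its continuous argument that vanishes on the edge $x_2=x_1$. It is invariant under translation by $(\ell,\ell)$.

On the other edge, $\alpha$ equals a constant $2\pi j$. By the symmetry of $Q$, the difference $\alpha(x_2,x_1+\ell)-\alpha(x_1,x_2)$ lies in $2\pi\mathbb Z$, so it is constant. Its values on the two edges are $2\pi j$ and $-2\pi j$. Thus $j=0$, and $\alpha$ vanishes on both edges.

Define
$$\delta(\Gamma)=\max|\alpha| .$$
This is independent of the parametrization. If $\Gamma$ is a circle, mapping it to the real line shows that $\delta=0$. Conversely, if $\delta=0$, send $\Gamma(x_1)$ to $\infty$ by $z\mapsto1/(z-\Gamma(x_1))$. The image curve has constant tangent direction, so $\Gamma$ is a circle.

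For non-antipodal pairs, $\alpha\equiv\beta_1+\beta_2\pmod{2\pi}$. To see this, move the geodesic segment between the two points onto the positive real axis by an isometry. So Proposition 2 applies to this $\alpha$.

### Proof of Theorem B

The annulus $\Sigma$ is conformally a flat cylinder. The function $t$ is harmonic and constant on each boundary component, so it is an affine function of the axial coordinate. We may therefore parametrize $\Sigma$ globally as $(F(x,y),y)$ on $(\mathbb R/\ell\mathbb Z)\times[0,h]$.

Each section is a regular simple closed curve. We obtain a function $\alpha(x_1,x_2,y)$ on
$$\mathcal D=\{0\le x_2-x_1\le\ell,\ 0\le y\le h\}.$$
It is continuous on $\mathcal D$ and smooth in the interior. The set $\mathcal D$ is compact modulo the period.

Let $f=\alpha$ or $f=-\alpha$. In both cases $\Delta_\varepsilon f=V_\varepsilon\sin f$. Use $\varepsilon=-1$ where $\sin f\ge0$, and $\varepsilon=+1$ where $\sin f<0$. This gives
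$$\max(\Delta_{+1}f,\Delta_{-1}f)\ge\kappa|\sin f|\ge-\kappa_0|f|. \tag{8}$$
On 𝕊² the non-antipodal pairs are dense, so (8) holds throughout the interior of $\mathcal D$ by continuity.

Let $g$ solve $g''+\kappa_0g=0$ with $g(0)=\delta(0)$ and $g(h)=\delta(h)$. By Lemma 1, $g$ exists and is nonnegative. Thus $f\le g(y)$ on $\partial\mathcal D$.

Suppose $c=\max_{\mathcal D}(f-g)/\phi$ is positive. Then $f-g-c\phi$ attains its maximum value $0$ at an interior point. At that point $f>0$, and for both signs of $\varepsilon$,
$$\Delta_\varepsilon f\le g''+c\phi''=-\kappa_0g-c\rho^2\phi<-\kappa_0f .$$
This contradicts (8). Hence $\delta(t)\le g(t)$.

For $\kappa=-1$ this is the claimed bound. For $\kappa\ge0$ the function $g$ is affine, and applying the bound to all horizontal sub-annuli gives convexity. ∎

Taking $\delta(0)=\delta(h)=0$ proves Theorem A for annuli, and in particular case 3.

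## 5. Arbitrary genus: reflection

From now on we are in case 1 or 2 of Theorem A. Let $D_i$ be the disc bounded by $C_i$. On the sphere we take $D_i\subset B$, so its radius is less than $\pi/2$.

Let $\gamma$ be a unit speed geodesic through the centres of both discs. On the sphere, let $\gamma(0)$ be the midpoint of $\gamma\cap B$. Use Fermi coordinates $(\xi,\lambda)$ about the geodesic orthogonal to $\gamma$ at $\gamma(0)$. The metric is $d\xi^2+\operatorname{cs}^2\xi\,d\lambda^2$, and $\gamma=\{\lambda=0\}$.

On the sphere, $B=\{|\xi|<\pi/2,\ |\lambda-\lambda_0|<\pi/2\}$ with $|\lambda_0|<\pi/2$. We regard $B$ as a subset of the strip $\{|\xi|<\pi/2,\ \lambda\in\mathbb R\}$ with the same metric.

In all cases the ambient space is now diffeomorphic to ℝ³. The field $K=\partial_\lambda$ is Killing, and the maps $\lambda\mapsto2c-\lambda$ are isometries. Let $P=\{\lambda=0\}$ be the flat vertical plane over $\gamma$, and let $\zeta=(\xi,t)$ be the projection onto $P$.

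Distance from a point of $\gamma$ is even in $\lambda$. It has positive $\lambda$-derivative for $\lambda>0$ (with $\lambda<\pi$ on the sphere). So two distinct points of $C_i$ with the same $\xi$ have opposite $\lambda$. Also, $K$ is tangent to $C_i$ exactly where $\lambda=0$, and points out of $D_i$ where $\lambda>0$.

**Lemma 3.** *$\Sigma$ is symmetric in $P$ and meets $P$ orthogonally. The field $K$ is transverse to $\Sigma\setminus P$, and $\zeta$ is injective on $\Sigma^+=\Sigma\cap\{\lambda\ge0\}$.*

*Proof.* Let
$$Z=\{(p,q)\in\Sigma^2:\ p\ne q,\ \zeta(p)=\zeta(q)\}\ \cup\ \{(p,p):K\in T_p\Sigma\}.$$
This set is compact, because $\zeta|_\Sigma$ is locally injective where $K$ is transverse. Put $\Lambda(p,q)=\frac12(\lambda(p)+\lambda(q))$. If one point of a pair in $Z$ lies on $\partial\Sigma$, then both lie on the same circle, and $\Lambda=0$.

Suppose $c=\max_Z\Lambda>0$. All maximizing pairs are then interior, and $K$ is transverse to $U=\Sigma\cap\{\lambda>c\}$. Let $U'$ be the set of points of $U$ whose mirror image in $\{\lambda=c\}$ lies in $\Sigma$. It is closed in $U$ and misses $\partial\Sigma$.

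*$U'$ is nonempty.* This is clear if some maximizing pair has $p\ne q$. Otherwise $K$ is tangent to $\Sigma$ at an interior point $p$ with $\lambda(p)=c$. In suitable linear coordinates $(z_1,z_2)$ on $P$, write $\Sigma$ near $p$ as $z_2=f(\lambda,z_1)$.

By maximality of $c$, the difference $f(\lambda,z_1)-f(\lambda',z_1)$ does not vanish for $\lambda>\lambda'$ and $\lambda+\lambda'>2c$. So it has a fixed sign there. Hence $f(\lambda,z_1)-f(2c-\lambda,z_1)$ does not change sign for $\lambda\ge c$. This difference of two minimal graphs vanishes on $\lambda=c$ and has zero gradient at $p$. By the Hopf lemma it vanishes near $p$, so $U'\neq\emptyset$.

*$U'$ is open.* Near $p\in U'$, write $\Sigma$ as $\lambda=f(\zeta)$. By maximality of $c$, near the mirror point of $p$ the surface lies in $\{\lambda\le2c-f(\zeta)\}$. By the maximum principle, it coincides there with the reflected graph.

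Thus some component of $U$ misses $\partial\Sigma$, and $\lambda$ has an interior maximum on it. The level sets of $\lambda$ are totally geodesic. By the maximum principle and analyticity, $\lambda$ is constant on $\Sigma$, which is absurd. So $\max_Z\Lambda=0$, and likewise $\min_Z\Lambda=0$. This proves transversality and injectivity.

Together with the two horizontal discs, $\Sigma$ bounds a compact region. An orbit of $K$ that crosses the interior of $\Sigma$ transversally must therefore meet $\Sigma$ again. Since $\Lambda\equiv0$ on $Z$, it does so at the mirror point. Hence $\Sigma$ is symmetric in $P$.

At an interior point of $\Sigma\cap P$, the tangent plane is invariant under the reflection, so it is orthogonal or tangent to $P$. In the tangent case, $\Sigma$ is locally a graph $\lambda=f(\zeta)$ with $f=-f$. This forces $\Sigma\subset P$, which is impossible. At the boundary points on $P$, the field $K$ is tangent to the circle, so orthogonality holds there too. ∎

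Put $S=\Sigma\cap\{\lambda>0\}$. The surface $\Sigma^+$ is connected, being the quotient of $\Sigma$ by the reflection. So the interior of $S$ is connected. Let $\nu$ be the unit normal pointing into the enclosed region. Then
$$\langle\nu,K\rangle<0\quad\text{on }S. \tag{9}$$

We also use Fermi coordinates $(s,u)$ about $\gamma$ itself, with metric $du^2+\operatorname{cs}^2u\,ds^2$. Here $u$ has the sign of $\lambda$, and $s=\xi$ on $\gamma$. On the sphere, symmetry gives $|\lambda|<\pi/2$ on $\Sigma$, so these coordinates are valid on $\Sigma$ with $|s|,|u|<\pi/2$. Let $e_s,e_u$ be the unit coordinate fields.

**Lemma 4.** *Every critical point $p$ of $t|_\Sigma$ is an interior point lying on $P$. Near $p$, the surface is a graph $t=\tau(s,u)$, even in $u$, with $\tau_{ss}(p)=-\tau_{uu}(p)\ne0$.*

*Proof.* At $p$ the horizontal field $K$ is tangent to $\Sigma$, so $p\in P$. The Jacobi field
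$$\langle\nu,K\rangle=\pm\frac{\tau_\lambda}{\sqrt{1+|\nabla\tau|^2}}$$
is negative on $S$ and zero on $P$. The Hopf lemma gives $0\ne\tau_{\lambda\lambda}(p)=|K|^2\tau_{uu}(p)$. Minimality at $p$ gives $\tau_{ss}+\tau_{uu}=0$. ∎

**Lemma 5.** *$\Sigma\cap P$ contains two smooth arcs $s=s_-(t)$ and $s=s_+(t)$, $0\le t\le h$, on which $t|_\Sigma$ has no critical point. They join, respectively, the left endpoints and the right endpoints of the diameters $D_i\cap\gamma$.*

*Proof.* The map $\zeta$ takes $\Sigma^+$ homeomorphically onto a compact connected planar domain $\Omega\subset\{0\le t\le h\}$. Its boundary consists of $\Sigma\cap P$ and the two diameters. The outer boundary curve contains both diameters, since they lie on the edges of the strip. The rest of it consists of two smooth arcs, which meet these edges transversally.

Suppose one of these arcs has a horizontal tangent at $p$. Then $p$ is a critical point of $t|_\Sigma$. If $\tau_{uu}(p)<0$, then $\Omega$ is locally $\{t\le\tau(s,0)\}$, and $\tau_{ss}(p)>0$. If $\tau_{uu}(p)>0$, both inequalities are reversed. In either case $\Omega$ is strictly concave at $p$.

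Traverse the outer boundary counterclockwise, starting along the lower diameter with tangent angle $0$. By concavity, on the two arcs the tangent angle can meet a multiple of $\pi$ only while strictly decreasing.

On the first arc, the angle starts in $(0,\pi)$ and ends in $(0,\pi)-2\pi j$ for an integer $j\ge0$. Moreover, $j=0$ only if this arc has no horizontal tangent. The second arc gives an integer $j'\ge0$ in the same way. The total turning, including the four corners, is $2\pi(1-j-j')$. By the theorem of turning tangents it equals $2\pi$. So $j=j'=0$. ∎

## 6. A nonnegative function on the half surface

Orient $M$ so that $Je_u=e_s$. Where $dt\ne0$, let $n$ be the normalized horizontal part of $\nu$. Choose the sign of $x$ in (2) so that $JT=n$, and write
$$T=\cos\beta\,e_u+\sin\beta\,e_s,\qquad n=\cos\beta\,e_s-\sin\beta\,e_u .$$
Then $\omega$, $k$, $e^{i\beta}$ and the operator $\Delta=\partial_x^2+\partial_y^2$ are globally defined away from the critical points of $t$. By (9), $n$ is the inner normal of $D_i$ along the boundary circles. So $k>0$ there.

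On $S$ define
$$\mu=\operatorname{ct}u\,\sin\beta,\qquad W=(\mu-k)\cosh\omega .$$
Geometrically, $\mu$ is the curvature of the constant curvature curve tangent to the section at a point and at its mirror image.

**Lemma 6.** *On $S$ we have $\Delta W=VW$, where $V$ is smooth and $V\ge\kappa$.*

*Proof.* Apply §3 to $F_2=F$ and $F_1(x_1,y)=F(-x_1,y)^*$, where $*$ denotes reflection in $\gamma$. At $(x_1,x_2)=(-x,x)$ we have
$$r=2u,\qquad \beta_2=\beta,\qquad \beta_1=-\beta,\qquad \omega_1=\omega_2=\omega .$$
Put $A_c(x,y)=\alpha(-x,x+c,y)$. Then $A_0=0$, and Proposition 2 gives $\Delta A_c=V_{-1}\sin A_c$. By (6),
$$\partial_cA_c\big|_{c=0}=-\omega_y-\operatorname{ct}u\,\cosh\omega\,\sin\beta=-W .$$
Differentiating the equation at $c=0$ gives $\Delta W=VW$, with $V=V_{-1}(-x,x,y)\ge\kappa$. ∎

We need two computations along a section. Let $\sigma$ be arclength in the direction $T$. In Fermi coordinates,
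$$u_\sigma=\cos\beta,\qquad s_\sigma=\frac{\sin\beta}{\operatorname{cs}u},\qquad \beta_\sigma=k+\kappa\operatorname{tn}u\,\sin\beta. \tag{10}$$

**Behaviour at $P$.** By (10), $(\operatorname{cs}u\,\sin\beta)_\sigma=k\,(\operatorname{sn}u)_\sigma$. Therefore
$$\big((\mu-k)\operatorname{sn}u\big)_\sigma=-k_\sigma\operatorname{sn}u. \tag{11}$$
Near a noncritical point of $\Sigma\cap P$, the function $(\mu-k)\operatorname{sn}u=\operatorname{cs}u\sin\beta-k\operatorname{sn}u$ is smooth on $\Sigma$. It vanishes on $P$, where $T=\pm e_u$. So $\mu-k$ extends smoothly across $P$. Put $\sigma=0$ at the point on $P$. By symmetry $k$ is even in $\sigma$, and integrating (11) gives
$$\mu-k=-\tfrac13k_{\sigma\sigma}(0)\,\sigma^2+O(\sigma^3). \tag{12}$$

**Graph form.** Put
$$v=2\int_0^u\frac{\operatorname{sn}z}{\operatorname{cs}^2z}\,dz .$$
This is an even analytic function of $u$, with $v=u^2+O(u^4)$ and $\kappa v+2=2/\operatorname{cs}u$.

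Where $u>0$ and $\sin\beta>0$, the sections are graphs over $s$, and we regard $v$ as a function of $(s,t)$. From (10),
$$v_s=2\operatorname{tn}u\,\cot\beta=\frac{2\cos\beta}{\mu}, \tag{13}$$
$$v_{ss}=\frac{2\cot^2\beta}{\operatorname{cs}u}-\frac{2k\operatorname{sn}u}{\sin^3\beta}-\frac{2\kappa\operatorname{sn}^2u}{\operatorname{cs}u\,\sin^2\beta}.$$
Consequently
$$w:=v_{ss}+\kappa v+2=\frac{2\operatorname{sn}u}{\sin^3\beta}\,(\mu-k). \tag{14}$$

**Lemma 7.** *$W$ vanishes on the boundary semicircles and at the noncritical points of $\Sigma\cap P$. It is positive on $S$ near every critical point of $t$. Moreover, $W\ge0$ on $S$.*

*Proof.* The first assertion follows from (11) and (12).

Let $p$ be a critical point, and use Lemma 4. On $S$ near $p$, both $\tau_u$ and $\tau_\lambda$ have the sign of $\tau_{uu}(p)$. Since $n=\pm\nabla\tau/|\nabla\tau|$, inequality (9) gives $\langle n,e_u\rangle<0$. Thus $\sin\beta>0$ there, and (14) applies.

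Since $\tau$ is even in $u$, we can write $\tau=\hat\tau(s,v)$ with $\hat\tau$ analytic and $\hat\tau_v(p)=\tau_{uu}(p)/2\ne0$. The equation $t=\hat\tau(s,v)$ therefore defines a smooth function $v(s,t)$ on a full neighbourhood of $\zeta(p)$. At $\zeta(p)$,
$$v=0,\qquad v_s=0,\qquad v_{ss}=-2\tau_{ss}/\tau_{uu}=2 .$$
So $w=4$ at $\zeta(p)$. By continuity and (14), $W>0$ on $S$ near $p$.

Now suppose $W$ is negative somewhere. By the two assertions just proved, $W/\phi(t)$ attains a negative minimum $-c$ at an interior point of $S$. At that point, by Lemma 6 and (1),
$$0\le\Delta(W+c\phi)=-c\,(V+\rho^2)\,\phi<0,$$
a contradiction. ∎

## 7. Monotonicity and the end of the proof

Let $k_\pm(t)$ be the value of $k$ on the arc $s=s_\pm(t)$ of Lemma 5. Along these arcs $n$ is parallel to $e_s$. By continuity from $t=0$, we have $n=e_s$ on the left arc and $n=-e_s$ on the right arc. Define
$$m_-=(k_-^2+\kappa)\,s_-'-k_-',\qquad m_+=-(k_+^2+\kappa)\,s_+'-k_+' .$$
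For a surface in ℝ³ foliated by circles with centre $c(t)$ and radius $R(t)$, these reduce to Riemann's first integral $\pm c'/R^2$.

**Lemma 8.** *Both $m_-$ and $m_+$ are nonincreasing on $[0,h]$.*

*Proof.* Each arc is orthogonal to the sections, so it is a line $x=\text{const}$. By symmetry, $\omega_x=0$ and $k_x=0$ on it. By (2), $\sinh\omega=\mp s_\pm'$. Using (4), we get
$$m_\pm=(k^2+\kappa)\sinh\omega-k_y=\kappa\sinh\omega+\frac{\omega_{yy}}{\cosh\omega}=-\frac{\omega_{xx}}{\cosh\omega}.$$
Let $\Theta=\arctan(\sinh\omega)$, so that $d\Theta=d\omega/\cosh\omega$. Then $k=-\Theta_y$ near the arc, and $m_\pm=-\Theta_{xx}$ on it. Hence
$$m_\pm'=-\Theta_{xxy}=k_{xx}=\cosh^2\omega\;k_{\sigma\sigma}.$$
By Lemma 7 and (12), $k_{\sigma\sigma}\le0$ on the arc. ∎

**Proof of Theorem A, cases 1 and 2.** For $t$ near $0$ or $h$, the section is a single closed curve, smoothly close to the boundary circle. It meets $P$ exactly at $s_-(t)$ and $s_+(t)$. On the circle $\mu=k>0$, so $\mu>0$ on these nearby sections. Thus $\sin\beta>0$ where $u>0$, and that half of the section is a graph over $(s_-,s_+)$.

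By (12) and (13), at the endpoints we have
$$v(s_\pm)=0,\qquad v_s(s_\pm)=\mp2/k_\pm .$$
Put $R=(s_+-s_-)/2$, $\bar s=(s_++s_-)/2$, and
$$E(t)=2\operatorname{tn}R-\frac1{k_-}-\frac1{k_+}.$$
On the sphere $R<\pi/2$, so in all cases $\operatorname{cs}(s-\bar s)>0$ on $[s_-,s_+]$. Integrating by parts twice gives
$$\int_{s_-}^{s_+}w\,\operatorname{cs}(s-\bar s)\,ds=4\operatorname{sn}R-2\operatorname{cs}R\Big(\frac1{k_-}+\frac1{k_+}\Big)=2\operatorname{cs}R\;E(t). \tag{15}$$
By Lemma 7 and (14), $w\geq 0$. So $E\ge0$ near $t=0$ and near $t=h$.

At $t=0$ and $t=h$ we have $k_-=k_+=k=\operatorname{ct}R$, so $E=0$. In particular, $E'(h)\le0$. Using $\operatorname{tn}'=1+\kappa\operatorname{tn}^2$, at these two heights we also find
$$k^2E'=(k^2+\kappa)(s_+'-s_-')+k_-'+k_+'=-(m_-+m_+). \tag{16}$$

Suppose $W\not\equiv0$. By Lemmas 6 and 7 and the strong maximum principle, $W>0$ in the connected interior of $S$. By the Hopf lemma, $W_y>0$ on the open lower semicircle. By (14), there is then a fixed $s$-interval on which $w\ge c\,t$ for small $t$, with $c>0$. Since $w\ge0$ elsewhere, (15) gives $E'(0)>0$. Now (16) yields
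$$(m_-+m_+)(0)<0\le(m_-+m_+)(h).$$
This contradicts Lemma 8.

Hence $W\equiv0$. By Lemma 7, $t$ has no critical points on $\Sigma$. So $\Sigma$ is an annulus, and each section is a simple closed curve. By (11), $k_\sigma=0$ on $S$, and by symmetry and continuity $k_\sigma=0$ on all of $\Sigma$. Every section is therefore a circle. ∎
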